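\documentclass{amsart}
\usepackage{amsmath,amssymb}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{prop}[theorem]{Proposition}
\newtheorem{cor}[theorem]{Corollary}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\theoremstyle{remark}
\newtheorem{question}[theorem]{Question}
\newtheorem{remark}[theorem]{Remark}

\newcommand{\Z}{\mathbb{Z}}
\newcommand{\Q}{\mathbb{Q}}
\newcommand{\cC}{\mathcal{C}}
\newcommand{\cG}{\mathcal{G}}
\newcommand{\Hom}{\mathrm{Hom}}

\title{Stably doubly slice knots and the double concordance group}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
Zeeman showed that $K\#-K$ is doubly slice for every knot $K$, so knots modulo doubly slice knots form a group. Its identity class consists of the stably doubly slice knots: those $K$ for which $K\#J$ is doubly slice for some doubly slice $J$. It is a long-standing question whether such a knot must be doubly slice. We show that the answer is no, in both the smooth and topological categories.

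In fact, a knot is smoothly stably doubly slice if and only if it is slice and algebraically doubly slice. This determines the smooth double concordance group in terms of the ordinary concordance group and Seifert forms. We also obtain rational homology spheres $Y$ and $Z$ such that $Z$ and $Y\#Z$ embed in $S^4$ but $Y$ does not. The construction makes three satellite axes freely homotopic in one slice disk exterior, while killing one of them in each of three other 4-manifolds.
\end{abstract}

\maketitle

\section{Introduction}
\label{Intro}

A knot is \emph{doubly slice} if it is the transverse intersection of an unknotted 2-sphere in $S^4$ with the equator. The basic example is $R=9_{46}$. It bounds a genus one surface made from a disk and two unknotted, untwisted bands $\alpha$ and $\beta$, with Seifert matrix $\left(\begin{smallmatrix}0&2\\1&0\end{smallmatrix}\right)$. Surgering this surface along $\alpha$ in one hemisphere and along $\beta$ in the other sweeps out a 3-ball.

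Now tie the band $\alpha$ into a knot $B$ and call the result $R(B)$. This is a satellite whose axis is the meridian of that band. The surgery along $\beta$ is still available, so $R(B)$ is ribbon, but for suitable $B$ it is not doubly slice. We will see that connected sum with a doubly slice knot nevertheless makes it doubly slice.

Knots are oriented, and $-K$ denotes the reversed mirror image of $K$. We work smoothly unless we say ``topologically,'' which means locally flatly.

Doubly slice knots go back to Fox \cite{Fox}. Zeeman \cite{Zee} proved that $K\#-K$ is always doubly slice, and Sumners \cite{Sum} proved that a doubly slice knot has a hyperbolic Seifert form. There are many finer obstructions. They come from Casson--Gordon invariants (Gilmer--Livingston \cite{GL}), eta and $\rho$-invariants (Friedl \cite{Fri}, Kim \cite{Kim}, Cha--Kim \cite{CK}), correction terms (Meier \cite{Mei}), and triple linking numbers (Park--Powell \cite{PP}).

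\begin{definition}
A knot $K$ is \emph{stably doubly slice} if $K\#J$ is doubly slice for some doubly slice knot $J$. The \emph{double concordance group} $\cC_D$ is the set of knots under connected sum, where $K_0$ and $K_1$ are identified if $K_0\#J_0=K_1\#J_1$ for some doubly slice $J_0$ and $J_1$.
\end{definition}

The following question has accompanied this group since its early study; see \cite{Sto,Lev83,LM,Mei,Ors}.

\begin{question}
\label{MainQuestion}
Is every stably doubly slice knot doubly slice?
\end{question}

The algebraic version of the question has a positive answer, by Bayer-Fluckiger--Stoltzfus \cite{BS} and Orson \cite{Ors}. We show that the geometric version does not.

\begin{theorem}
\label{Example}
For every knot $B$ there is a doubly slice knot $J$, of genus at most three, such that $R(B)\#J$ is doubly slice. If the Levine--Tristram signature $\sigma_B(e^{2\pi i/3})$ is large enough in absolute value, then $R(B)$ is not topologically doubly slice.
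\end{theorem}

So the answer to Question \ref{MainQuestion} is ``no'' in both categories. Double branched covers give the following.

\begin{cor}
\label{Embedding}
There are rational homology 3-spheres $Y$ and $Z$ such that $Z$ and $Y\#Z$ embed smoothly in $S^4$, while $Y$ has no locally flat embedding in $S^4$.
\end{cor}

Our main theorem says that this is the general behavior. Let $\cC$ be the smooth concordance group, $\cG$ the algebraic concordance group, and $\cG_D$ the group of Seifert forms modulo S-equivalence and hyperbolic forms. Call a knot \emph{algebraically doubly slice} if its Seifert form is zero in $\cG_D$.

\begin{theorem}
\label{Main}
A knot is stably doubly slice if and only if it is slice and algebraically doubly slice. Moreover, the natural map $\cC_D\to\cC\times_{\cG}\cG_D$ is an isomorphism.
\end{theorem}

In particular, a slice and algebraically doubly slice knot is zero in $\cC_D$, even when one of the obstructions above shows that it is not doubly slice.

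Theorem \ref{Main} conflicts with one published statement. It is asserted in \cite{Mei} that the smoothly slice, topologically doubly slice knots form an infinitely generated subgroup of $\cC_D$. By Theorem \ref{Main} this subgroup is trivial. We have not traced the discrepancy to a particular step of that paper, and its theorem that the knots in question are not smoothly doubly slice is unaffected. Remark \ref{Mechanism} explains why the vanishing of an invariant on complementary metabolizers does not pass to stable classes.

The motivation for our construction is the work of Manchester \cite{Man}. He compares satellite operators whose axes become freely homotopic in a concordance exterior, and shows that they agree modulo $(1)$-solvable knots and cannot be told apart by Casson--Gordon invariants. This is a relative form of the theorem of Cochran--Friedl--Teichner \cite{CFT} that a satellite operation along an axis which is nullhomotopic in a slice disk exterior preserves topological sliceness.

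We use both halves of this principle at once. To the axis of $R(B)$ we add two new axes, chosen so that all three become freely homotopic in one slice disk exterior. There, the knot $B$ tied along the first axis can be undone by operations which involve all three. In each of the three other 4-manifolds that we need, one of the axes bounds a disk, and these operations have no effect. The idea of changing a derivative by operations which are invisible up to concordance is due to Cochran--Davis \cite{CD}; see also Davis--Martin--Otto--Park \cite{DMOP}. Our way of moving local operations around is borrowed from clasper calculus \cite{Hab}.

Section \ref{Background} collects definitions and two ways of recognizing doubly slice knots. Section \ref{Construction} contains the main construction, which proves the first half of Theorem \ref{Example}. In Section \ref{Conditions} we weaken its hypothesis, and in Section \ref{Metabolizers} we deduce Theorem \ref{Main}. In Section \ref{CG} we use Casson--Gordon invariants to finish Theorem \ref{Example} and prove Corollary \ref{Embedding}. That section does not depend on Sections \ref{Conditions} and \ref{Metabolizers}.

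\section{Background}
\label{Background}

A \emph{Seifert form} is a finitely generated free abelian group $V$ with a bilinear form $\theta$ such that $\omega(x,y)=\theta(x,y)-\theta(y,x)$ is unimodular. Define $s\colon V\to V$ by $\theta(x,y)=\omega(sx,y)$. Then
\[
\omega(sx,y)+\omega(x,sy)=\omega(x,y),
\]
and giving $\theta$ is equivalent to giving a pair $(\omega,s)$ with this property. We regard $V$ as a $\Z[s]$-module. The word \emph{summand} always means direct summand as an abelian group.

\begin{definition}
An \emph{isotropic submodule} of $V$ is an $s$-invariant summand on which $\omega$ vanishes. A \emph{metabolizer} is one of half rank, or equivalently a half rank summand on which $\theta$ vanishes. A metabolizer $M$ is \emph{complemented} if $V=M\oplus M'$ for another metabolizer $M'$. The form is \emph{metabolic} if it has a metabolizer, and \emph{hyperbolic} if it has a complemented one.
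\end{definition}

For example, the diagonal $\Delta\subset V\oplus-V$ is a metabolizer, with complement $\{(sx,sx-x)\}$. Thus $\cG_D$ is a group. Any two Seifert forms of a knot are S-equivalent \cite{Lev70}, so Sumners' theorem gives a homomorphism $\cC_D\to\cG_D$. Being metabolic is preserved by S-equivalence and by adding or removing a metabolic orthogonal summand \cite{Lev69}.

If $A\subset V$ is an isotropic submodule and $A^\perp$ is its annihilator under $\omega$, then $V_A=A^\perp/A$ is again a Seifert form, and
\[
\Gamma_A=\{(v,[v]) : v\in A^\perp\}
\]
is a metabolizer of $V\oplus-V_A$.

A \emph{derivative} on a genus $g$ Seifert surface $F$ is a link of $g$ disjoint curves on $F$ whose classes form a basis of a metabolizer. It is a \emph{slice derivative} if it bounds disjoint disks in $B^4$. Framings of curves on $F$ are always those given by $F$. When $F$ is written as a disk with bands, we use the same letter for a band and for its core curve. The following facts are standard.

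\begin{lemma}
\label{Standard}
\begin{enumerate}
\item Let $F$ have a slice derivative representing $M$, and let $\{\alpha_i,\beta_i\}$ be a symplectic basis of $H_1(F)$ such that the $\beta_i$ span $M$. Then $F$ is a disk with bands representing this basis, such that the cores $\beta_i$ form a slice derivative. The feet of the bands come in consecutive blocks $\alpha_i,\beta_i,\alpha_i,\beta_i$.
\item Every Seifert form with a chosen metabolizer is realized by a surface on which the metabolizer is represented by an unlink.
\item Every ribbon knot has a Seifert surface with a slice derivative.
\item Every slice knot is equal in $\cC_D$ to a ribbon knot.
\end{enumerate}
\end{lemma}

\begin{proof}
(1) A change of basis of $M$ is realized by sliding components of the derivative over one another. This preserves sliceness, since we can take parallel copies of the slice disks. Any two dual bases are related by Dehn twists along curves which miss the derivative and represent $\beta_i$ or $\beta_i+\beta_j$.

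(2) Embed the bands $\beta_i$ trivially, and let the bands $\alpha_i$ link as prescribed.

(3) See \cite[Corollary 7.4]{CD}; the derivative may be taken to be an unlink.

(4) This is an observation of Casson. Put a slice disk for $K$ in normal form, so that $K$ together with a split unlink is changed by band moves into an unlink. Some of these bands fuse $K$ and the split unlink into a knot $K_1$, and the others show that $K_1$ is ribbon. The knot $K\#-K_1$ is a fusion of $K\#-K$ with an unlink, so it is ribbon too. Hence $K\#-K_1\#K_1$ is ribbon, and it equals $K$ in $\cC_D$.
\end{proof}

We will recognize doubly slice knots in two ways. Both come from the fact that a 2-sphere bounding an embedded 3-ball is unknotted; compare \cite{Sum}.

\begin{lemma}
\label{Ball}
Suppose $F$ has slice derivatives $L^+$ and $L^-$ such that $L_i^+$ meets $L_j^-$ transversely in $\delta_{ij}$ points. Then $\partial F$ is doubly slice.
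\end{lemma}

\begin{proof}
Write $S^4=B^4_-\cup(S^3\times[-1,1])\cup B^4_+$. To the handlebody $F\times[-1,1]$, attach 2-handles along $L^\pm\times\{\pm1\}$ by thickening slice disks in $B^4_\pm$. This is possible because the framings are zero. The 2-handles cancel the 1-handles, so we obtain an embedded 3-ball. Its boundary meets $S^3\times\{0\}$ in $\partial F$.
\end{proof}

\begin{lemma}
\label{Invertible}
Let $S_1,\dots,S_n\subset S^3$ be disjoint once-punctured tori, where $S_i$ meets the knot $K$ exactly in an arc $\gamma_i\subset\partial S_i$. Let $K'$ be obtained from $K$ by replacing each $\gamma_i$ with the rest of $\partial S_i$. Let $a_i,b_i$ be curves in the interior of $S_i$ meeting transversely once. Suppose that each of $a=\bigcup a_i$ and $b=\bigcup b_i$ is a $0$-framed unlink split from $K$. Then $K\#-K'$ is doubly slice.
\end{lemma}

\begin{proof}
Choose disjoint disks for $a$, and disjoint disks for $b$, all missing $K$. Let $D$ be the complement of a small ball around a point of $K$, chosen so that $D$ contains these disks and the $S_i$.

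In $D\times[-1,1]$, attach 2-handles to $S_i\times[-\frac12,\frac12]$ along $a_i\times\{\frac12\}$ and $b_i\times\{-\frac12\}$, using the disks pushed upward and downward respectively. We obtain disjoint 3-balls. The $i$th ball meets $(K\cap D)\times[-1,1]$ exactly in the disk $\gamma_i\times[-\frac12,\frac12]$ in its boundary. Pushing these disks across the balls is an isotopy of $(K\cap D)\times[-1,1]$, fixed near the boundary of $D\times[-1,1]$. The resulting surface has middle level $K'\cap D$.

By Zeeman's theorem there is an unknotted sphere which meets a collar $S^3\times[-1,1]$ of the equator in $(K\#-K)\times[-1,1]$. Apply the isotopy above to the first summand. The sphere remains unknotted, and its cross-section is now $K'\#-K$. Finally, take the reversed mirror image.
\end{proof}

\section{Construction of a doubly slice summand}
\label{Construction}

In this section we prove the following theorem. It applies to $R(B)$, where the unknot $\beta$ is a slice derivative and $\alpha$ spans a complementary metabolizer. So it gives the first sentence of Theorem \ref{Example}, with $J=-K'$.

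\begin{theorem}
\label{Complemented}
Suppose $K$ has a genus $g$ Seifert surface with a slice derivative representing a complemented metabolizer. Then there is a knot $K'$ of genus at most $3g$ such that both $K'$ and $K\#-K'$ are doubly slice.
\end{theorem}

We first describe the operations we will use. Besides crossing changes, we need the $\Delta$-move. This is the local move on three strands which ties them together as in the Borromean rings. Murakami--Nakanishi \cite{MN} proved that two ordered oriented links are related by $\Delta$-moves if and only if they have the same pairwise linking numbers.

By a \emph{band move} on a disk with bands, we will mean a crossing change between two band segments or a $\Delta$-move among three band segments. A $\Delta$-move does not change the Seifert form. A crossing change affects only the entries which pair the cores of the two bands involved. Both moves have the following property:
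\begin{itemize}
\item[$(*)$] If one of the bands involved is deleted, the rest of the surface is unchanged up to isotopy.
\end{itemize}

Given a link $L$ on the surface, call a band \emph{private} to a component $L_i$ if $L$ meets the band in a single arc, which runs along the band and belongs to $L_i$.

\begin{lemma}
\label{Moves}
Let $F'$ be a disk with bands, and let $L\subset F'$ be a link with $F'\setminus L$ connected. Consider a crossing change or $\Delta$-move on the link $L\subset S^3$. For each strand involved, choose a band private to its component. Then the move can be achieved, up to isotopy, by a band move on the chosen bands.
\end{lemma}

\begin{proof}
The move takes place in a regular neighborhood of an arc or tripod $T$ which meets $L$ exactly in its endpoints. We may change $T$ by isotopies of the pair $(S^3,L)$. Slide the endpoints along $L$ into the chosen bands. If three endpoints lie on one component, we match them with the bands according to their cyclic order.

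By general position, the rest of $T$ meets $F'$ in finitely many points of $F'\setminus L$. Since $F'\setminus L$ is connected, we can join these points to $\partial F'$ by disjoint arcs in $F'\setminus L$. Push $T$ along these arcs and off the surface. This is an isotopy in the complement of $L$.

Now $T$ meets $F'$ only at its endpoints, and there the bands carry no other strands of $L$. After narrowing these bands, a regular neighborhood of $T$ meets $F'$ in one band segment for each endpoint. Perform the move on these segments.
\end{proof}

Fix a surface $F$ as in Theorem \ref{Complemented}. By Lemma \ref{Standard}, it is a disk with bands $\alpha_i^0,\beta_i^0$, where the link $\beta^0$ is slice and the classes $\alpha_i^0$ span a metabolizer. Here and below, omitting the index $i$ means taking the union over all $i$.

For each $i$, attach two punctured tori to $F$ along arcs of its boundary, with bands $\alpha_i^1,\beta_i^1$ and $\alpha_i^2,\beta_i^2$. Embed each one in its own small ball, with both cores $0$-framed unknots. Call the resulting surface $F'$.

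We place the new feet so that the $i$th block reads as follows along the boundary of the disk. The numbers name marked points, with two points on each foot of $\beta_i^0$.
\[
\begin{array}{cccccccccccc}
\alpha^0&\beta^0&\alpha^0&\alpha^1&\beta^1&\alpha^1&\beta^1&\beta^0&\beta^2&\alpha^2&\beta^2&\alpha^2\\
1&2,3&4&5&6&7&8&9,10&11&12&13&14
\end{array}
\]
The bands contain disjoint arcs joining the pairs
\[
(1,4),\ (2,10),\ (3,9),\ (5,7),\ (6,8),\ (11,13),\ (12,14),
\]
and the disk contains disjoint chords joining the pairs
\[
(1,14),\ (2,13),\ (3,6),\ (4,5),\ (7,12),\ (8,9),\ (10,11).
\]
Together they form three disjoint curves:
\begin{itemize}
\item $A_i$, through $1,4,5,7,12,14$, which runs over $\alpha_i^0$, $\alpha_i^1$ and $\alpha_i^2$;
\item $B_i^1$, through $3,6,8,9$, which runs over $\beta_i^0$ and $\beta_i^1$;
\item $B_i^2$, through $2,13,11,10$, which runs over $\beta_i^0$ and $\beta_i^2$.
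\end{itemize}
Set
\[
L^+=\beta^0\cup\alpha^1\cup\alpha^2,\qquad L^-=A\cup B^1\cup B^2.
\]

\begin{lemma}
\label{Curves}
\begin{enumerate}
\item The links $L^+$ and $L^-$ are geometrically dual: $\beta_i^0$ meets $A_i$ once, $\alpha_i^j$ meets $B_i^j$ once for $j=1,2$, and there are no other intersections. In particular, $F'\setminus L^-$ is connected.
\item With respect to $L^-$, the bands $\alpha_i^0,\alpha_i^1,\alpha_i^2$ are private to $A_i$, and the band $\beta_i^j$ is private to $B_i^j$ for $j=1,2$.
\item As framed links in $S^3$, $A$ is isotopic to $\alpha^0$, and each of $B^1$ and $B^2$ is isotopic to $\beta^0$.
\end{enumerate}
\end{lemma}

\begin{proof}
(1) Run the core $\beta_i^0$ between the two arcs in its band. Its chord then crosses only $(7,12)$. Run the core $\alpha_i^1$ from just after $5$ to just before $7$. Its chord crosses only $(3,6)$. Run the core $\alpha_i^2$ from just after $12$ to just before $14$. Its chord crosses only $(2,13)$.

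(2) This is immediate from the description of the curves.

(3) Consider one of the three links by itself. In each small ball it makes at most one detour, around a $0$-framed unknot, and this detour can be straightened.
\end{proof}

\begin{proof}[Proof of Theorem \ref{Complemented}]
We re-embed $F'$ in two steps, using Lemma \ref{Moves}.

First, the link $A$ has vanishing linking numbers and framings, since the $\alpha_i^0$ span a metabolizer. So $\Delta$-moves turn it into a $0$-framed unlink. By general position the tripods for these moves miss $B^1\cup B^2$. Realize each move on three bands, one of type $\alpha^0$, one of type $\alpha^1$ and one of type $\alpha^2$.

Second, crossing changes between components in different sublinks turn $L^-$ into the split union of $A$, $B^1$ and $B^2$. They do not alter the individual sublinks or their framings. Realize a crossing change between $A$ and $B^j$ on bands of types $\alpha^j$ and $\beta^j$. Realize one between $B^1$ and $B^2$ on bands of types $\beta^1$ and $\beta^2$.

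Now $L^-$ is the split union of an unlink and two copies of $\beta^0$, with all framings zero. So it is a slice derivative. Let $K'$ be the boundary of the re-embedded surface $F'$, and put
\[
a=\beta^1\cup\alpha^2,\qquad b=\alpha^1\cup\beta^2.
\]
For each kind of move that we used, the following table names a band involved in the move which is missed by $L^+$, one missed by $F\cup a$, and one missed by $F\cup b$.
\[
\begin{array}{c|ccc}
\text{bands in the move}&L^+&F\cup a&F\cup b\\ \hline
\alpha^0,\alpha^1,\alpha^2&\alpha^0&\alpha^1&\alpha^2\\
\alpha^1,\beta^1&\beta^1&\alpha^1&\beta^1\\
\alpha^2,\beta^2&\beta^2&\beta^2&\alpha^2\\
\beta^1,\beta^2&\beta^1&\beta^2&\beta^1
\end{array}
\]
By $(*)$, each of these three sets is unchanged up to isotopy, together with its framings.

Thus $L^+$ is still the $0$-framed split union of $\beta^0$ and an unlink, so it is a slice derivative. By Lemmas \ref{Curves}(1) and \ref{Ball}, the knot $K'$ is doubly slice. Also, $\partial F$ is still $K$, and each of $a$ and $b$ is still a $0$-framed unlink split from $K$. By Lemma \ref{Invertible}, the knot $K\#-K'$ is doubly slice.
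\end{proof}

\begin{remark}
In the exterior of the slice disk obtained from $L^-$, the meridians of the bands $\alpha_i^0,\alpha_i^1,\alpha_i^2$ are all meridians of the disk bounded by $A_i$. These are the three freely homotopic axes of the introduction. The first row of the table records which of them dies in each of the other three 4-manifolds.
\end{remark}

\section{Some conditions that guarantee stable double sliceness}
\label{Conditions}

A slice derivative need not represent a complemented metabolizer, even when the Seifert form is hyperbolic. We begin removing this restriction. Call two metabolizers \emph{clean} with respect to each other if their sum is a summand. Write $[K]$ for the class of $K$ in $\cC_D$.

\begin{prop}
\label{Clean}
Suppose $K$ has a Seifert surface $F$ with a slice derivative representing $M$. If $M$ is clean with respect to some complemented metabolizer $G$, then $[K]=0$.
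\end{prop}

\begin{proof}
Let $V=H_1(F)$ and $A=M\cap G$. We will construct a knot $K_1$ such that Theorem \ref{Complemented} applies to both $K_1$ and $K\#-K_1$.

The summand $M+G$ lies in $A^\perp$ and has the same rank, so $M+G=A^\perp$. Hence $M/A$ and $G/A$ are complementary metabolizers of $V_A$. Choose a symplectic basis of $V$, consisting of pairs $(a_i,e_i)$ and $(c_j,d_j)$, such that
\[
A=\langle a_i\rangle,\qquad M=\langle a_i,c_j\rangle,\qquad G=\langle a_i,d_j\rangle.
\]
By Lemma \ref{Standard}, we may realize it by bands so that $a\cup c$ is a slice link.

Next to the block of $c_j,d_j$, attach a small punctured torus with $0$-framed unknotted bands $c_j',d_j'$. Order the feet as $c,d,c,d,d',c',d',c'$. Four nested chords then give disjoint curves $C_j$ and $D_j$, representing $c_j+c_j'$ and $d_j+d_j'$ for suitable orientations. Call the new surface $F'$, and let $L=a\cup C\cup D$. The classes of its components form a basis of a half rank summand, so $F'\setminus L$ is connected. The bands $a_i$, $c_j'$, $d_j'$ are private to $a_i$, $C_j$, $D_j$ respectively. The framed link $a\cup C$ is isotopic to $a\cup c$.

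Crossing changes, each involving at least one strand of $D$, turn $D$ into an unlink split from $a\cup C$. By Lemma \ref{Moves}, realize each of them between a band of type $d'$ and a band of type $a$, $c'$ or $d'$. Then add full twists to the bands $d_j'$ to make $D$ zero framed. Let $K_1$ be the boundary of the resulting surface $F'$. By $(*)$, the surface with the bands $d'$ deleted is unchanged. So $L$ is a slice derivative, and $c'$ is a $0$-framed unlink split from $F$.

We now compute the Seifert form of $F'$. No move paired a band $c'$ with a band of $F$ or with another band $c'$. No move paired a band $d'$ with a band $c$, $d$ or $e$. The corresponding entries are therefore zero. The remaining new entries are determined by the vanishing of $\theta$ on the components of $L$:
\begin{gather*}
\theta(d_j',a_i)=\theta(a_i,d_j')=0,\qquad \theta(d_i',d_j')=0,\\
\theta(c_i',d_j')=-\theta(c_i,d_j),\qquad \theta(d_j',c_i')=-\theta(d_j,c_i).
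\end{gather*}
So the form is $V\oplus-V_A$, and $L$ represents $\Gamma_A$.

This metabolizer is complemented. Indeed, let $G'$ be a metabolizer complementary to $G$. Then $A^\perp=G\oplus X$ with $X=G'\cap A^\perp$, and $V_A=(G/A)\oplus X$. Given $(v,u)\in V\oplus V_A$, there is exactly one $w\in A^\perp$ which has the same $G$-component as $v$ and the same $X$-component as $u$. Therefore the metabolizer $G'\oplus(G/A)$ is complementary to $\Gamma_A$. By Theorem \ref{Complemented}, $[K_1]=0$.

Finally, consider the boundary connected sum $F\natural-F'$, which is a Seifert surface for $K\#-K_1$ with form $V\oplus-V\oplus V_A$. Extend the arc along each band of $F$ across the disk to the connected sum arc, keeping these arcs disjoint, and join it to its mirror image in $-F$. The resulting link is the double of a tangle $\tau$, so it bounds the disks $\tau\times I$ in $B^3\times I$. Together with the split unlink $c'$ it forms a slice derivative. This derivative represents $\Delta\oplus(M/A)$, which is complemented since both terms are. By Theorem \ref{Complemented}, $[K\#-K_1]=0$. Hence $[K]=0$.
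\end{proof}

\begin{cor}
\label{Compare}
Let $K_1$ and $K_2$ have Seifert surfaces with the same form $V$, carrying slice derivatives which represent $M_1$ and $M_2$ respectively. If $M_1$ and $M_2$ are clean, then $[K_1]=[K_2]$.
\end{cor}

\begin{proof}
The knot $K_1\#-K_2$ has a slice derivative representing $M_1\oplus M_2$ in $V\oplus-V$. This is clean with respect to $\Delta$, since the quotient by their sum is $V/(M_1+M_2)$. Apply Proposition \ref{Clean}.
\end{proof}

\section{Changing the metabolizer}
\label{Metabolizers}

Given a Seifert form $V$ with a metabolizer $M$, let
\[
\Phi(V,M)\in\cC_D
\]
be the class of any knot which has a Seifert surface with form $V$ and a slice derivative representing $M$. Such a knot exists by Lemma \ref{Standard}(2). Its class is well defined by Corollary \ref{Compare} with $M_1=M_2$. The function $\Phi$ is additive under orthogonal sums and changes sign when $V$ does. It vanishes on complemented metabolizers, and it takes equal values on clean pairs. The rest of the argument uses only these properties, until the proof of Theorem \ref{Main}.

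\begin{prop}
\label{Independent}
The class $\Phi(V,M)$ does not depend on $M$.
\end{prop}

Before proving this, we need two lemmas. The first compares a form with its reductions.

\begin{lemma}
\label{Reduction}
Let $A\subset V$ be an isotropic submodule, and let $M$ be a metabolizer such that $A+M$ is a summand. Then the image $M_A$ of $M\cap A^\perp$ in $V_A$ is a metabolizer, and
\[
\Phi(V,M)-\Phi(V_A,M_A)=\Phi(V\oplus-V_A,\Gamma_A).
\]
In particular, the left side does not depend on $M$.
\end{lemma}

\begin{proof}
The submodule $M_A$ is annihilated by $\omega$, and it has half rank by linear algebra over $\Q$. It is a summand because $V_A/M_A$ embeds in $V/(A+M)$.

The inclusion of $V$ identifies $V/A$ with $(V\oplus V_A)/\Gamma_A$. Under this identification the image of $M\oplus M_A$ is $(A+M)/A$. So $M\oplus M_A$ and $\Gamma_A$ are clean, and $\Phi$ takes the same value on them.
\end{proof}

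A \emph{linking module} is a finite $\Z[s]$-module $T$ with a nonsingular symmetric pairing $\lambda\colon T\times T\to\Q/\Z$ such that $\lambda(sx,y)+\lambda(x,sy)=\lambda(x,y)$. A \emph{cover} of $T$ is a surjection of $\Z[s]$-modules $P\to T$, written $p\mapsto[p]$, where $P$ is finitely generated and free over $\Z$.

The second lemma uses a theorem of Wall \cite[Theorem 6]{Wal}. It says that every quadratic form $q\colon T\to\Q/\Z$ on a finite abelian group, with nonsingular associated bilinear form, is the discriminant form of an even lattice. That is, there is an even nondegenerate symmetric lattice $(N,b)$, with dual lattice $X\subset N\otimes\Q$, such that $T\cong X/N$ and $q([x])=b(x,x)/2$ modulo $\Z$.

\begin{lemma}
\label{Presentation}
Every linking module $T$ has a cover $X\to T$, with kernel $N$, and a symmetric form $b\colon X\times X\to\Q$ such that
\begin{enumerate}
\item $b$ reduces to $\lambda$ modulo $\Z$,
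\item $n\mapsto b(n,\cdot)$ is an isomorphism $N\to\Hom(X,\Z)$, and
\item $b(sx,y)+b(x,sy)=b(x,y)$.
\end{enumerate}
\end{lemma}

\begin{proof}
The function $q(x)=\lambda(sx,x)$ is a quadratic form with associated bilinear form $\lambda$. Wall's theorem gives $N$, $X$ and $b$ satisfying (1) and (2). It remains to define the action of $s$ on $X$.

Lift the action on $T$ to any endomorphism $s_0$ of $X$, and put
\[
E(x,y)=b(x,y)-b(s_0x,y)-b(x,s_0y).
\]
This form is symmetric, and it is integral by (1). It is even, since $E(x,x)/2$ reduces to $q([x])-\lambda(s[x],[x])=0$ modulo $\Z$. So $E(x,y)=E_1(x,y)+E_1(y,x)$ for some integral bilinear form $E_1$. By (2), we can write $E_1(x,y)=b(ux,y)$ for a homomorphism $u\colon X\to N$. Then $s=s_0+u$ lifts the action on $T$ and satisfies (3).
\end{proof}

\begin{proof}[Proof of Proposition \ref{Independent}]
Let $M$ and $M'$ be metabolizers of $V$. By Lemma \ref{Reduction} with $A=M\cap M'$, we may assume that $M\cap M'=0$. We will show that $\Phi(V,M)-\Phi(V,M')$ depends only on a linking module, and then compute it using Lemma \ref{Presentation}.

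\emph{Step 1: a model.} For a cover $P\to T$ of a linking module, set
\[
V(P)=\{(p,f)\in P\oplus\Hom(P,\Q) : f(p')\equiv\lambda([p],[p'])\bmod\Z\text{ for all }p'\in P\},
\]
with
\[
\omega((p,f),(p',f'))=f'(p)-f(p'),\qquad s(p,f)=(sp,\,f\circ(1-s)).
\]
Define
\[
M_P=\{(0,f): f\in\Hom(P,\Z)\},\qquad M_P'=\{(p,0): [p]=0\}.
\]
The form $\omega$ is integral because $\lambda$ is symmetric. It is unimodular because it vanishes on $M_P$ and pairs $M_P$ perfectly with $V(P)/M_P\cong P$. The identity relating $\omega$ and $s$ is immediate. So $V(P)$ is a Seifert form with metabolizers $M_P$ and $M_P'$. Put
\[
\delta(P)=\Phi(V(P),M_P)-\Phi(V(P),M'_P).
\]

The triple $(V,M,M')$ has this form. To see this, write each $v\in V$ as $v'+v''$, with $v'\in M'\otimes\Q$ and $v''\in M\otimes\Q$. Let
\[
P=\{v' : v\in V\},\qquad T=P/M'\cong V/(M\oplus M'),\qquad f_v(p)=\omega(p,v'').
\]
Then $\omega(v,w)=f_w(v')-f_v(w')$. Hence $\lambda(v,w)=f_v(w')$ is symmetric modulo $\Z$. It vanishes when $v\in M\oplus M'$, so it defines a pairing on $T$. If $f_v$ is integral, then $f_v=f_m$ for some $m\in M$ by unimodularity, and so $v-m\in M'$. Thus $\lambda$ is nonsingular. Since $f_{sv}=f_v\circ(1-s)$, we have a linking module.

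The map $v\mapsto(v',f_v)$ preserves $\omega$ and $s$. It is an isomorphism $V\to V(P)$, because both forms are unimodular of the same rank. It takes $M$ to $M_P$ and $M'$ to $M_P'$.

\emph{Step 2: $\delta(P)$ depends only on $T$.} Let $P_0\subset P$ be a submodule which is a summand and which still maps onto $T$. Put
\[
A=\{(0,f)\in M_P : f|_{P_0}=0\}.
\]
This is an isotropic submodule, and $A^\perp$ consists of the pairs $(p,f)$ with $p\in P_0$. Restricting $f$ to $P_0$ gives an isomorphism $V(P)_A\cong V(P_0)$. It takes $(M_P)_A$ to $M_{P_0}$ and $(M'_P)_A$ to $M'_{P_0}$.

The sum $A+M_P=M_P$ is a summand. To see that $A+M'_P$ is a summand, suppose that a nonzero multiple of $(p,f)$ lies in it. Then $f$ vanishes on $P_0$, so $\lambda([p],\cdot)$ vanishes on the image of $P_0$, which is all of $T$. Hence $[p]=0$ and $f$ is integral, so $(p,f)\in A+M'_P$. Lemma \ref{Reduction} now gives $\delta(P)=\delta(P_0)$.

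For any two covers $P$ and $X$ of $T$, we conclude that $\delta(P)=\delta(P\oplus X)=\delta(X)$.

\emph{Step 3: the computation.} Take $X$ from Lemma \ref{Presentation}. Then
\[
G=\{(x,b(x,\cdot)) : x\in X\}
\]
is a metabolizer of $V(X)$, and it is complementary to $M_X$. By Lemma \ref{Presentation}(2), each element of $M_X$ has the form $(n,b(n,\cdot))-(n,0)$ with $n\in N$. So $G$ is also complementary to $M_X'$. Therefore $\Phi$ vanishes on both $M_X$ and $M_X'$, and $\delta(X)=0$.
\end{proof}

We now prove Theorem \ref{Main}.

\begin{proof}[Proof of Theorem \ref{Main}]
By Proposition \ref{Independent}, we may write $\Phi(V)$ for any metabolic form $V$. This function is additive and vanishes on hyperbolic forms.

It is also invariant under S-equivalence. To see this, realize $V$ by a surface with a slice derivative. Any elementary enlargement of $V$ is realized by adding a tube to this surface, with its feet away from the derivative. The boundary knot does not change, and the old derivative together with a meridian of the tube is a slice derivative. Since the relations defining $\cG_D$ preserve the property of being metabolic, $\Phi(V)$ depends only on the class of $V$ in $\cG_D$.

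Let $K$ be slice and algebraically doubly slice. By Lemma \ref{Standard}(3) and (4), we have $[K]=\Phi(V)$ for a metabolic form $V$ which has the same class in $\cG_D$ as a Seifert form of $K$. This class is zero, so $[K]=0$. Thus $\cC_D\to\cC\times_{\cG}\cG_D$ is injective. Conversely, a stably doubly slice knot maps to zero in both $\cC$ and $\cG_D$. This proves the first statement.

For surjectivity, let $K$ have Seifert form $V_K$, and let $V$ be algebraically concordant to $V_K$. By Lemma \ref{Standard}(2), some slice knot $K_1$ has Seifert form $V\oplus-V_K$. Then $K\#K_1$ is concordant to $K$, and its Seifert form equals $V$ in $\cG_D$.
\end{proof}

\begin{remark}
Lemma \ref{Standard}(4) uses a Morse function on a smooth disk. We therefore make no claim about the topological analogue of Theorem \ref{Main} for knots which are only topologically slice. Theorem \ref{Example} does settle Question \ref{MainQuestion} in both categories.
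\end{remark}

\section{Casson--Gordon invariants}
\label{CG}

It remains to show that $R(B)$ need not be doubly slice. The argument is that of Gilmer--Livingston \cite{GL}, and we include it for completeness.

Let $\Sigma(K)$ denote the double branched cover of $K$, and let $\zeta=e^{2\pi i/3}$. For a character $\chi\colon H_1(Y)\to\Z/3$ of a closed oriented 3-manifold, Casson and Gordon \cite{CG} define a rational number $\sigma(Y,\chi)$. If $r$ copies of $(Y,\chi)$ bound a compact oriented topological 4-manifold $W$ over $\Z/3$, then $r\sigma(Y,\chi)$ is the twisted signature of $W$ minus its ordinary signature. We will also use Gilmer's bound \cite[Proposition 1.4]{Gil}: for a surjective character of prime order $p$, each twisted Betti number of $W$ is at most the corresponding mod $p$ Betti number.

\begin{prop}
\label{NoEmbedding}
If $|\sigma_B(\zeta)|$ is large enough, then $\Sigma(R(B))$ has no locally flat embedding in $S^4$.
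\end{prop}

\begin{proof}
Write $Y=\Sigma(R(B))$. The group $H_1(Y)\cong H_1(\Sigma(R))$ is presented by $\left(\begin{smallmatrix}0&3\\3&0\end{smallmatrix}\right)$, with generators the lifts of the meridians of the two bands. The axis has two lifts, representing $\pm y$ for a nonzero class $y$. The manifold $Y$ is obtained from $\Sigma(R)$ by replacing neighborhoods of these lifts with exteriors of $B$. If $\chi(y)\neq0$, the satellite formula (compare \cite{Lit}) gives
\begin{equation}
\label{Satellite}
|\sigma(Y,\chi)-\sigma(\Sigma(R),\chi)|=2|\sigma_B(\zeta)|.
\end{equation}
To verify this, take a 4-manifold bounded by the $0$-surgery on $B$, with fundamental group $\Z$ and signature zero. Its signature twisted by $\zeta^{\pm1}$ is $\sigma_B(\zeta)$. Glue a copy of it, along the surgery solid torus, to a neighborhood of each lift of the axis in the boundary of a 4-manifold computing $\sigma(\Sigma(R),\chi)$. Both the ordinary and the twisted signatures add.

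Now suppose that $Y$ separates $S^4$ into $W_1$ and $W_2$. By Mayer--Vietoris and Alexander duality,
\[
H_1(Y)\cong H_1(W_1)\oplus H_1(W_2),\qquad H_1(W_i)\cong\Z/3,\qquad H_2(W_i)=0.
\]
The two projections are characters $\chi_1$ and $\chi_2$ of $H_1(Y)$, and $\chi_i$ extends over $W_i$. Since $H_2(W_i;\Z/3)$ has dimension one, Gilmer's bound gives $|\sigma(Y,\chi_i)|\le1$. At least one $\chi_i$ is nonzero on $y$. This contradicts \eqref{Satellite} as soon as
\[
2|\sigma_B(\zeta)|>1+\max_\chi|\sigma(\Sigma(R),\chi)|.\qedhere
\]
\end{proof}

\begin{proof}[Proof of Theorem \ref{Example} and Corollary \ref{Embedding}]
The knot $J$ was constructed in Theorem \ref{Complemented}. The double cover of $S^4$ branched over an unknotted sphere is $S^4$. So the double branched cover of a doubly slice knot embeds in $S^4$, in either category.

Take $B$ as in Proposition \ref{NoEmbedding}, for instance a connected sum of enough right-handed trefoils. Then $R(B)$ is not topologically doubly slice, and $Y=\Sigma(R(B))$ and $Z=\Sigma(J)$ are as required.
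\end{proof}

\begin{remark}
\label{Mechanism}
The obstruction above says that a function on characters is small on two complementary subspaces. It may help to see directly why this does not survive stabilization.

Let $K=R(B)$, and let $K'$ be the knot of Section \ref{Construction}. Characters on $\Sigma(K')$ have coordinates $x_j,y_j\in\Z/3$ for $j=0,1,2$, namely their values on the meridians of the bands $\beta^j$ and $\alpha^j$. With suitable orientations, the two slice disks for $K'$ give the complementary subspaces
\[
\{y_0=x_1=x_2=0\}\quad\text{and}\quad\{y_0=y_1=y_2,\ x_0+x_1+x_2=0\}.
\]
The two slice disks for $K\#-K'$ identify the invariant of $K'$ with the invariant of $K$ at $(x_0,y_0)$, on the subspaces
\[
\{y_1=x_2=0\}\quad\text{and}\quad\{x_1=y_2=0\}.
\]
Each of the first two subspaces meets each of the last two inside $\{y_0=0\}$. So the four conditions together say nothing about the characters of $K$ with $y_0\ne0$. The same holds for any additive invariant used in this way, including correction terms.
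\end{remark}

\end{document}
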